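\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diag}{\mathrm{diag}}

\title{Length Independent Algorithms for Sparsifying $k$-Step Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We sparsify the $k$-step random walk on a weighted undirected graph in time bounded independently of $k$. Given $n$ vertices and $m$ edges, our algorithm outputs an $\eps$-spectral sparsifier with $O(\eps^{-2}n\log n)$ edges in expected time $O(m+\eps^{-2}n\log n\cdot\log^3(2\min\{k,1/\eps\}))$. For constant $\eps$ this is $O(m+n\log n)$, for all walk lengths and all edge weights. The algorithm rests on two new routines. One finds leverage score upper bounds of sum $O(n)$ in time $O(m+n\log n)$, which gives spectral sparsification in linear time. The other sparsifies an arbitrary Schur complement in time $O(m+\eps^{-2}n\log n)$.
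\end{abstract}

\section{Introduction}

The transition probabilities of a $k$-step random walk on an undirected graph $G$ define another undirected graph, $G^k$. It is usually dense, so algorithms that use it, such as the Laplacian solver of Peng and Spielman~\cite{PS14}, need a sparse approximation computed directly from $G$.

Cheng, Cheng, Liu, Peng and Teng~\cite{CCLPT15} gave such an algorithm with quadratic dependence on $k$, and reduced the dependence to polylogarithmic for even $k$ by repeated squaring. Murtagh, Reingold, Sidford and Vadhan~\cite{MRSV19} did the same for all $k$, and Ahmadinejad et al.~\cite{APPSV23} obtained a stronger form of approximation that extends to Eulerian graphs. All of these running times multiply $m$ by a power of $\log n$. Jindal, Kolev, Peng and Sawlani~\cite{JKPS17} moved this overhead onto the number of vertices. Up to $\log\log n$ factors, their density independent algorithm takes time $m+k^2\eps^{-2}n\log^4n$. They name $m+n\log^2n$ as a target for sparsification, even when $k=1$.

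We go below that target for every $k$. All running times in this paper are in expectation, in the real RAM model of Section~\ref{sec:background}, and the weights are arbitrary positive reals.

\begin{theorem}[Sparsifying Walks of Any Length]\label{thm:main}
Given a graph $G$ with $n$ vertices and $m$ edges, an integer $k\ge1$ and $\eps\in(0,1)$, we can compute with high probability an $\eps$-sparsifier of $G^k$ with $O(\eps^{-2}n\log n)$ edges in time
\[
O\left(m+\eps^{-2}n\log n\cdot\log^3\left(2\min\{k,1/\eps\}\right)\right).
\]
\end{theorem}

The natural goal is $O(m+\eps^{-2}n\log n)$, the size of the input plus the bound on the size of the output. We reach it for all $k$ when $\eps$ is constant, and for all $\eps$ when $k$ is constant. We have not removed the last factor when both $k$ and $1/\eps$ are large. No such factor appears in the two results behind Theorem~\ref{thm:main}.

\begin{theorem}[Sparsifying Schur Complements]\label{thm:schur}
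Given $G$, a vertex set $C$ meeting every component, and $\eps\in(0,1)$, we can compute with high probability an $\eps$-sparsifier of the Schur complement of $G$ onto $C$ with $O(\eps^{-2}|C|\log n)$ edges in time $O(m+\eps^{-2}n\log n)$.
\end{theorem}

\begin{theorem}[Bounding Resistances]\label{thm:er}
In time $O(m+n\log n)$ we can compute numbers $r_e$ with $\sum_ew_er_e=O(n)$ that, with high probability, are upper bounds on the effective resistances of all edges.
\end{theorem}

Theorem~\ref{thm:er} gives an $\eps$-sparsifier of $G$ with $O(\eps^{-2}n\log n)$ edges in $O(m)$ time: we sample by these bounds, unless $G$ is already that sparse. To our knowledge this was known only for denser graphs. Koutis, Levin and Peng~\cite{KLP15} take time $O(m)$ plus about $\eps^{-2}n\log^{10}n$. The method of Spielman and Srivastava~\cite{SS11}, run with the solver of Jambulapati and Sidford~\cite{JS21}, takes time $m\log n(\log\log n)^{O(1)}$. For Schur complements, Durfee et al.~\cite{DKPRS17} take time about $m\log^3n+\eps^{-2}n\log^5n$.

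In Section~\ref{sec:walks} we derive the first two theorems from the third. A walk of geometrically distributed length is a Schur complement, whatever its mean. A concatenation of $O(1/\eps)$ such walks approximates a walk of fixed length, and we form it with the symmetrized products of~\cite{MRSV19}. Each product, and each step of our Schur complement algorithm, uses the sampler of~\cite{JKPS17}, which picks an edge by its leverage score and grows a walk around it. The new step for Schur complements is a recursion that discards the terminals once they outnumber the other vertices.

In Section~\ref{sec:er} we prove Theorem~\ref{thm:er}. We follow Kyng, Lee, Peng, Sachdeva and Spielman~\cite{KLPSS16} in interleaving elimination with the uniform sampling of Cohen et al.~\cite{CLMMPS15}. As in~\cite{SS11}, resistances are read from $O(\log n)$ random potentials. Normally each potential costs a linear system solve, and each edge reads all of them. We instead draw a potential in $O(n)$ time, without scanning the edges, and we process an edge in constant amortized time.

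\section{Background}\label{sec:background}

We use a real RAM. Arithmetic, comparisons, square roots, the integer part of a number or of its logarithm, and drawing a uniform or Gaussian variable take unit time. So do the usual operations on words of $O(\log n)$ bits. Integer parts are used only for rounding and bucketing. After linear preprocessing, a discrete distribution can be sampled in constant time~\cite{Vose91}, and so can a step of a random walk.

The letter $n$ always refers to the original input, and logarithms are to base $2$. Auxiliary graphs have $q=O(n)$ vertices and $n^{O(1)}$ edges, possibly parallel. For these we prove and use Theorems~\ref{thm:schur} and~\ref{thm:er} with $q$ in place of $n$ outside the logarithm. \emph{With high probability} (w.h.p.) means with probability $1-n^{-c}$ for any prescribed constant $c$. We analyze each routine assuming that its w.h.p.\ events occur. Stopping the algorithm after polynomially many steps makes the contribution of failures to the expected time negligible. We assume $\eps>1/n$, since otherwise every Schur complement and product below can be computed exactly in $O(n^3)=O(\eps^{-2}n)$ time.

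\subsection{Walks and Schur Complements}

A graph $G=(V,E,w)$ has adjacency matrix $A$, degrees $d_u$, degree matrix $D=\diag(A\one)$ and Laplacian $L_G=D-A$. We assume the input has no isolated vertices. The $k$-step walk graph is defined by
\[
L_{G^k}=D-A(D^{-1}A)^{k-1}=D^{1/2}(I-M^k)D^{1/2},\qquad M=D^{-1/2}AD^{-1/2}.
\]
Loops do not affect a Laplacian. We delete them except where they are needed to keep prescribed degrees.

Let $C$ meet every component and put $F=V\setminus C$. The Schur complement $\Sc(G,C)$ is the graph on $C$ with
\[
y^TL_{\Sc(G,C)}y=\min\{x^TL_Gx:\ x|_C=y\}.
\]
The minimizer is the harmonic extension $x_u=\E\,y(z_u)$, where $z_u$ is the first vertex of $C$ on a random walk from $u$. Expanding the inverse of the $F\times F$ block of $L_G$ gives a second description. Each directed walk $\pi=(u_0,\dots,u_l)$ with ends in $C$ and interior in $F$ contributes an edge $u_0u_l$ of weight $w(\pi)/2$, where
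\begin{equation}\label{eq:walk}
w(\pi)=\prod_{i=1}^{l}w_{u_{i-1}u_i}\Big/\prod_{i=1}^{l-1}d_{u_i}.
\end{equation}

\subsection{Approximation and Sampling}

We call $H$ an \emph{$\eps$-sparsifier} of $G$ if $e^{-\eps}L_G\preceq L_H\preceq L_G$. Up to rescaling this is the usual notion. Errors add under composition, and the relation passes to Schur complements. The effective resistance is
\[
R_G(u,v)=\sup_x\frac{(x_u-x_v)^2}{x^TL_Gx}.
\]
Both $R_G$ and $\sqrt{R_G}$ satisfy the triangle inequality, and Schur complements preserve resistances. The leverage score of an edge is $\tau_e=w_eR_G(e)\le1$.

\begin{lemma}[\cite{SS11,Tropp12}]\label{lem:sample}
There is a constant $c_0\ge1$ such that, for $\eps\in(0,1]$, each of the following gives w.h.p.\ a graph $H$ with $e^{-\eps/2}L_G\preceq L_H\preceq e^{\eps/2}L_G$.
\begin{enumerate}
\item Keep each edge independently with probability $p_e\ge\min\{1,c_0\eps^{-2}\tau_e\log n\}$, and give it weight $w_e/p_e$.
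\item Given $\theta_e\ge\tau_e$ with sum $S$, draw $N\ge c_0\eps^{-2}S\log n$ edges independently with probabilities $\theta_e/S$, and give each weight $w_eS/(N\theta_e)$.
\end{enumerate}
\end{lemma}

Multiplying the weights by $e^{-\eps/2}$ then gives an $\eps$-sparsifier. We do this without further mention.

\begin{lemma}[{\cite[Theorem 2]{CLMMPS15}}]\label{lem:reweight}
For any graph on $q$ vertices and any $\alpha>0$, we can lower the weights of at most $q/\alpha$ edges, possibly to zero, so that every leverage score of the new graph is at most $\alpha$.
\end{lemma}

\subsection{Dominant Sets}

A set $F$ of non-isolated vertices is \emph{dominant} if each $u\in F$ has weight at most $d_u/5$ to $F$. A random walk leaves such a set in $O(1)$ expected steps. The next two lemmas are versions of results in~\cite{KLPSS16}. We prove the forms we need in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:dominant}
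Given a set $U$ of non-isolated vertices, we can find in linear time a dominant set $F\subseteq U$ with $|F|\ge|U|/25$.
\end{lemma}

\begin{lemma}\label{lem:detschur}
Fix a constant $\gamma>0$. Given a connected graph $G$ with $m$ edges and a dominant set $F$, we can deterministically compute a $\gamma$-sparsifier of $\Sc(G,V\setminus F)$ with $O(m)$ edges in $O(m)$ time.
\end{lemma}

\section{Random Walk Sparsification via Schur Complements}\label{sec:walks}

This section assumes Theorem~\ref{thm:er}. With Lemma~\ref{lem:sample}, that theorem lets us $\delta$-sparsify any explicit graph to $O(\delta^{-2}q\log n)$ edges in time $O(m+\delta^{-2}q\log n)$.

\subsection{Sampling Short Walks}

We need two variants of the sampler of~\cite{JKPS17}. The second has been used for Schur complements before, for example in~\cite{DPPR17}.

\begin{lemma}\label{lem:layers}
Let $p\le3$, and let $B_1,\dots,B_p$ be nonnegative matrices such that $D_i=\diag(B_i^T\one)=\diag(B_{i+1}\one)$ is invertible for $i<p$. Suppose $B=B_1D_1^{-1}B_2\cdots D_{p-1}^{-1}B_p$ is square, and let $P$ be the graph with adjacency matrix $(B+B^T)/2$. Suppose the nonzero entries have lengths $r_i(a,b)\ge0$ such that every walk $\pi=(u_0,\dots,u_p)$ through nonzero entries satisfies
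\[
R_P(u_0,u_p)\le r(\pi):=\sum_ir_i(u_{i-1},u_i).
\]
Let $S=\sum_{i,a,b}B_i(a,b)r_i(a,b)$. Then we can compute w.h.p.\ a $\delta$-sparsifier of $P$ with $O(\delta^{-2}S\log n)$ edges, in time linear in this number and the size of the input.
\end{lemma}

\begin{proof}
View $P$ as having an edge of weight $w(\pi)/2$ for each walk $\pi$, where $w(\pi)$ is the term that $\pi$ contributes to $B$. This edge has leverage score at most $w(\pi)r(\pi)/2$. Choose $(i,a,b)$ with probability $B_i(a,b)r_i(a,b)/S$. Extend it forwards using the normalized rows of the later matrices, and backwards using the normalized columns of the earlier ones. We obtain $\pi$ with index $i$ with probability $w(\pi)r_i(u_{i-1},u_i)/S$, and hence $\pi$ with probability $w(\pi)r(\pi)/S$. This is the distribution in part 2 of Lemma~\ref{lem:sample}. A sample receives weight $S/(2Nr(\pi))$ and takes constant time.
\end{proof}

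\begin{lemma}\label{lem:eliminate}
If $F$ is dominant in $G$, we can compute w.h.p.\ a $\delta$-sparsifier of $\Sc(G,V\setminus F)$ with $O(\delta^{-2}q\log n)$ edges in time $O(m+\delta^{-2}q\log n)$.
\end{lemma}

\begin{proof}
Take $r_e$ from Theorem~\ref{thm:er}, and let $r(\pi)$ be the sum of $r_e$ along $\pi$. It bounds the resistance between the ends of $\pi$. Choose a directed edge with probability $w_er_e/S$, where $S=2\sum_ew_er_e=O(q)$, and walk from both ends until they are outside $F$. By~\eqref{eq:walk}, summing over the position of the chosen edge, we obtain $\pi$ with probability $w(\pi)r(\pi)/S$. A sample takes constant expected time, and Lemma~\ref{lem:sample} applies as before.
\end{proof}

\subsection{Schur Complements}

Eliminating dominant sets shrinks the graph quickly only while a constant fraction of its vertices are non-terminals. When they are few, we give each of them a single private terminal and recurse on that smaller graph.

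Let $F=V\setminus C$, and let $F_1$ consist of the vertices of $F$ with a neighbor in $C$. Let $Q$ be the $F_1\times C$ matrix of edge weights and $\Delta=\diag(Q\one)$. Form $G^\circ$ from $G[F]$ by attaching to each $u\in F_1$ a new leaf, with weight $\Delta_{uu}$. Write $C^\circ$ for the set of leaves, which we index by $F_1$.

\begin{algorithm}[ht]
\caption{$\mathrm{Schur}(G,C,\eps)$}\label{alg:schur}
\textbf{Input:} A graph $G$ on $q$ vertices, terminals $C$, and an error $\eps$.

\textbf{Output:} An $\eps$-sparsifier of $\Sc(G,C)$.
\begin{enumerate}
\item Set $\delta=\eps/3000$ and $\eps'=0.999\eps$. Replace $G$ by a $\delta$-sparsifier. If $F=\emptyset$, return it.
\item If $|F|>q/4$, eliminate a dominant subset of $F$ of size at least $q/100$ by Lemma~\ref{lem:eliminate}, with error $\delta$. Call the result $G'$, and set $H=\mathrm{Schur}(G',C,\eps')$.
\item Otherwise set $H^\circ=\mathrm{Schur}(G^\circ,C^\circ,\eps')$. Let $P$ be the graph on $C$ with adjacency matrix $Q^T\Delta^{-1}(\Delta-L_{H^\circ})\Delta^{-1}Q$. Let $H$ be $G[C]$ plus a $\delta$-sparsifier of $P$.
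\item Return a $\delta$-sparsifier of $H$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:schur}]
We first justify Step 3 of Algorithm~\ref{alg:schur}. Given $y\in\mathbb R^C$, put $z=\Delta^{-1}Qy$. For $u\in F_1$ and any real $x_u$,
\[
\sum_cQ_{uc}(x_u-y_c)^2=\Delta_{uu}(x_u-z_u)^2+\sum_cQ_{uc}(z_u-y_c)^2.
\]
Minimizing the energy over $x\in\mathbb R^F$ therefore gives
\begin{equation}\label{eq:lift}
y^TL_{\Sc(G,C)}y=y^TL_{G[C]}y+\sum_{u,c}Q_{uc}(z_u-y_c)^2+z^TL_{\Sc(G^\circ,C^\circ)}z.
\end{equation}
Extending by zero on $F$ shows that $L_{H^\circ}\preceq L_{\Sc(G^\circ,C^\circ)}\preceq\Delta$. So $\Delta-L_{H^\circ}$ is entrywise nonnegative, with row sums $\Delta\one$. Hence $P$ is a graph with degrees $Q^T\one$, and
\begin{equation}\label{eq:P}
y^TL_Py=\sum_{u,c}Q_{uc}y_c^2-z^T\Delta z+z^TL_{H^\circ}z=\sum_{u,c}Q_{uc}(z_u-y_c)^2+z^TL_{H^\circ}z.
\end{equation}
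Comparing with~\eqref{eq:lift}, we see that $G[C]+P$ is an $\eps'$-sparsifier of $\Sc(G,C)$.

To sparsify $P$, let $\Gamma$ be the graph on $F_1\cup C$ with the edges of $Q$ and of $H^\circ$. The right side of~\eqref{eq:P} is the energy of $(z,y)$ in $\Gamma$, so $R_P\le R_\Gamma$ on $C$. Apply Theorem~\ref{thm:er} to $\Gamma$ and give loops length zero. By the triangle inequality, Lemma~\ref{lem:layers} applies to the matrices $Q^T$, $\Delta-L_{H^\circ}$, $Q$, with $S=O(q)$.

In either branch the total error is at most $3\delta+\eps'=\eps$. Apart from its one recursive call, the algorithm takes time $O(m+\eps^{-2}q\log n)$. That call has $O(\eps^{-2}q\log n)$ edges and at most $0.99q$ vertices, because $G^\circ$ has at most $2|F|\le q/2$ vertices. Thus $q/\eps^2$ falls by a factor $0.99/0.999^2<0.992$ at each level, and the times form a geometric series.
\end{proof}

\subsection{Powers}

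Fix the degree matrix $D$ of the input. A \emph{walk matrix} is a symmetric, entrywise nonnegative $X$ with $XD^{1/2}\one=D^{1/2}\one$. Its eigenvalues lie in $[-1,1]$. We identify it with the graph whose adjacency matrix is $D^{1/2}XD^{1/2}$, and whose Laplacian is therefore $D^{1/2}(I-X)D^{1/2}$. Write $\tilde X\sim_aX$ if
\[
-a(I-X)\preceq\tilde X-X\preceq a(I-X).
\]
A $\delta$-sparsifier of $X$ has degrees at most $D$. Adding loops turns it into a walk matrix $\tilde X\sim_\delta X$.

\begin{lemma}\label{lem:product}
Let $X$ and $Y$ be commuting walk matrices with $Y\succeq0$, and let $a,\delta\le1/8$. Given walk matrices $\tilde X\sim_aX$ and $\tilde Y\sim_aY$, we can compute w.h.p.\ a walk matrix $\tilde W\sim_{4a+2\delta}XY$ with $O(\delta^{-2}n\log n)$ nonzero entries, in time linear in this number and the size of the input. If $X\succeq0$, then $\tilde W\sim_{a+a^2+2\delta}XY$.
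\end{lemma}

\begin{proof}
Put $W=(\tilde X\tilde Y+\tilde Y\tilde X)/2$, $E_X=\tilde X-X$ and $E_Y=\tilde Y-Y$. Then
\[
v^T(W-XY)v=v^TE_XYv+v^TXE_Yv+v^TE_XE_Yv.
\]
We can write $E_X=(I-X)^{1/2}E'(I-X)^{1/2}$ with $\|E'\|\le a$, and likewise for $E_Y$. With the notation $\|v\|_B^2=v^TBv$, this gives
\begin{align*}
|v^TE_XYv|&\le a\|v\|_{I-X}\|Yv\|_{I-X}\le\tfrac a2\,v^T(I-X)(I+Y^2)v,\\
|v^TXE_Yv|&\le a\|Xv\|_{I-Y}\|v\|_{I-Y}\le\tfrac a2\,v^T(I-Y)(I+X^2)v,\\
|v^TE_XE_Yv|&\le a^2\|I-X\|^{1/2}\|v\|_{I-X}\|v\|_{I-Y}.
\end{align*}
Since $X$ and $Y$ commute, we may compare eigenvalues. We have $I-X\preceq2(I-XY)$ and $I-Y\preceq I-XY$, so $W\sim_{4a}XY$. If $X\succeq0$, then $I-X\preceq I-XY$ and $\|I-X\|\le1$. Moreover, for $x,y\in[0,1]$,
\[
(1-x)(1+y^2)+(1-y)(1+x^2)\le(1-x)(1+y)+(1-y)(1+x)=2(1-xy).
\]
So in this case $W\sim_{a+a^2}XY$.

In both cases $I-W\succeq\frac12(I-XY)$, so $I-\tilde X$ and $I-\tilde Y$ are at most $5(I-W)$. Hence $R_W\le5R_{\tilde X}$ and $R_W\le5R_{\tilde Y}$. Apply Theorem~\ref{thm:er} to $\tilde X$ and $\tilde Y$, multiply the bounds by $5$, and give loops length zero. Lemma~\ref{lem:layers}, applied to the two adjacency matrices with $S=O(n)$, gives a $\delta$-sparsifier of $W$. This adds at most $2\delta$ to the error.
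\end{proof}

The next lemma, proved in Appendix~\ref{sec:deferred}, removes the dependence on $k$. It is a relative-error form of the classical approximation of $e^{-y}$ by $(1+y/h)^{-h}$.

\begin{lemma}\label{lem:scalar}
For integers $\ell\ge h\ge2$ and $x\in[0,1]$,
\[
0\le(1+\ell x/h)^{-h}-(1-x)^\ell\le\frac6h\left(1-(1-x)^\ell\right).
\]
\end{lemma}

\begin{algorithm}[ht]
\caption{$\mathrm{SparsifyWalk}(G,k,\eps)$}\label{alg:walk}
\textbf{Input:} A graph $G$, an integer $k\ge2$, and an error $\eps$.

\textbf{Output:} An $\eps$-sparsifier of $G^k$.
\begin{enumerate}
\item Set $\ell=\lfloor k/2\rfloor$, $h=\min\{\ell,\lceil600/\eps\rceil\}$, $p=2\lfloor\log h\rfloor$ and $\delta=\eps/(300(p+1))$.
\item Let $Y=M^2$ if $h=\ell$, and $Y=(I+\frac\ell h(I-M^2))^{-1}$ otherwise. Compute $\tilde Y\sim_\delta Y$ by Algorithm~\ref{alg:schur}.
\item Approximate $Y^h$ by binary powering, using Lemma~\ref{lem:product} for each product.
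\item If $k$ is odd, multiply by $M$ using Lemma~\ref{lem:product}.
\item Divide the weights of the resulting graph by $1+\eps/8$, and return an $\eps/2$-sparsifier of it.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k=1$ we sparsify $G$. Otherwise we run Algorithm~\ref{alg:walk}.

As noted in~\cite{JKPS17}, $G^2$ is the Schur complement onto one side of the bipartite double cover of $G$, whose Laplacian is $\left(\begin{smallmatrix}D&-A\\-A&D\end{smallmatrix}\right)$. This implements Step 2 when $h=\ell$. Otherwise let $s=\ell/h$, multiply the weights of the cover by $s$, and attach a leaf of weight $d_u$ to each vertex $u$ on that side. The Schur complement onto the leaves has Laplacian
\[
D-D(D+sL_{G^2})^{-1}D=D^{1/2}(I-Y)D^{1/2}.
\]
Here $Y=\frac1{1+s}\sum_{j\ge0}(\frac s{1+s})^jM^{2j}$. So in both cases $Y$ is a positive semidefinite walk matrix, and Step 2 takes time $O(m+\delta^{-2}n\log n)$. By Lemma~\ref{lem:scalar}, applied to the eigenvalues of $I-M^2$, we have $Y^h\sim_{\eps/100}M^{2\ell}$.

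Step 3 makes at most $p$ products. The error after $i$ of them satisfies $a_0=\delta$ and $a_{i+1}\le a_i+a_i^2+2\delta$. Since $h\le601/\eps$, we have $\eps(p+1)\le20$, and so $(3(p+1)\delta)^2\le\delta$. By induction, $a_i\le3(i+1)\delta\le\eps/100$. Thus Step 3 approximates $M^{2\ell}$ with error at most $\eps/40$. Step 4 takes $\tilde X=X=M$ and leaves an error of at most $\eps/10+2\delta\le\eps/8$. After rescaling we have an $\eps/2$-sparsifier of $G^k$, and the output is an $\eps$-sparsifier.

The total time is $O(m+(p+1)\delta^{-2}n\log n)=O(m+(p+1)^3\eps^{-2}n\log n)$.
\end{proof}

\section{Resistance Estimation in Linear Time}\label{sec:er}

We now prove Theorem~\ref{thm:er}, without using Section~\ref{sec:walks}. We may treat components separately, so all graphs here are connected. Set $\eta=1/100$.

\subsection{Random Potentials}

\begin{definition}
A \emph{chain} for $H$ is a sequence of graphs $H=H_0,\dots,H_l$ on vertex sets $V_0\supset\dots\supset V_l$ with $|V_l|=1$, such that for each $i<l$:
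\begin{enumerate}
\item $F_i=V_i\setminus V_{i+1}$ is dominant in $H_i$, and $|F_i|\ge|V_i|/25$;
\item $H_{i+1}$ is an $\eta$-sparsifier of $\Sc(H_i,V_{i+1})$.
\end{enumerate}
Each $H_i$ is stored so that a random walk step takes constant time.
\end{definition}

The errors in a chain may compound to a power of $n$. This does no harm, because the number of vertices shrinks faster than they grow. We need one inequality about dominant sets.

\begin{lemma}\label{lem:exit}
Let $F$ be dominant in $H$, and let $z_u$ be the first vertex outside $F$ on a random walk from $u$. For every vector $x$,
\[
\sum_{u\in F}d_u\,\E(x_u-x_{z_u})^2\le9\,x^TL_Hx.
\]
\end{lemma}

\begin{proof}
Put $y_u=\E(x_u-x_{z_u})^2$, which is zero outside $F$. Conditioning on the first step and using $(a+b)^2\le3a^2+\frac32b^2$ gives
\[
d_uy_u\le\sum_vw_{uv}\left(3(x_u-x_v)^2+\tfrac32y_v\right).
\]
Summing over $u\in F$ yields $\sum_ud_uy_u\le6x^TL_Hx+\frac3{10}\sum_vd_vy_v$.
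\end{proof}

\begin{lemma}\label{lem:potential}
Given a chain for a graph $H$ on $q$ vertices, we can draw in time $O(q)$ a random vector $\phi$ such that $\E\,\phi^TL_H\phi=O(q)$ and, for every pair $u,v$,
\[
\Pr\left[(\phi_u-\phi_v)^2\ge R_H(u,v)\right]\ge3/4.
\]
\end{lemma}

\begin{proof}
Let $s=900$ and $\sigma=1000$. Set $\phi=0$ on $V_l$. For $i=l-1,\dots,0$ and each $a\in F_i$, run $s$ independent walks in $H_i$ from $a$ until they leave $F_i$, at vertices $z_{a,1},\dots,z_{a,s}$. Set
\begin{equation}\label{eq:phi}
\phi_a=\frac1s\sum_{j=1}^s\phi(z_{a,j})+\frac{\sigma e^{\eta i/2}}{\sqrt{d_a}}\,\xi_a,
\end{equation}
where $d_a$ is the degree in $H_i$ and the $\xi_a$ are independent standard Gaussians. Each vertex takes constant expected time.

\emph{Energy.} Condition on the values on $V_{i+1}$, and let $\bar\phi$ be their harmonic extension in $H_i$. The values on $F_i$ are then independent, with means $\bar\phi_a$. By Lemma~\ref{lem:exit}, the conditional expectation of $\phi^TL_{H_i}\phi$ is
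\[
\bar\phi^TL_{H_i}\bar\phi+\sum_{a\in F_i}d_a\Var(\phi_a)\le(1+9/s)\,\bar\phi^TL_{H_i}\bar\phi+\sigma^2e^{\eta i}|F_i|.
\]
The energy of $\bar\phi$ is the energy in the Schur complement, which is at most $e^\eta\phi^TL_{H_{i+1}}\phi$. Since $1+9/s\le e^\eta$ and $\frac{24}{25}e^{3\eta}<1$,
\[
\E\,\phi^TL_H\phi\le\sigma^2\sum_ie^{3\eta i}(24/25)^iq=O(q).
\]

\emph{Separation.} Fix $u\ne v$. Choose $x$ vanishing on $V_l$ with $x^TL_Hx=1$ and $(x_u-x_v)^2=R_H(u,v)$. The definition of a chain gives $x^TL_{H_i}x\le1$ for all $i$. Once the walks are fixed, \eqref{eq:phi} defines a linear map $\xi\mapsto\phi$. It sends to $x$ the vector with entries
\[
\xi^*_a=\frac{\sqrt{d_a}}{\sigma e^{\eta i/2}}\Big(x_a-\frac1s\sum_jx(z_{a,j})\Big),\qquad a\in F_i.
\]
By convexity and Lemma~\ref{lem:exit}, $\E\|\xi^*\|^2\le9\sigma^{-2}\sum_ie^{-\eta i}\le1/1000$. So $\|\xi^*\|^2\le1/125$ with probability at least $7/8$. Fix such walks and write $\phi_u-\phi_v=\langle g,\xi\rangle$. Since $\langle g,\xi^*\rangle=x_u-x_v$, Cauchy--Schwarz gives $\|g\|^2\ge125R_H(u,v)$. A centered Gaussian of this variance has square below $R_H(u,v)$ with probability less than $1/8$.
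\end{proof}

Let $J$ be a large constant multiple of $\log n$. A \emph{sketch} of $G$ is a list of vectors $\phi^1,\dots,\phi^J$ such that, for every pair $u,v$, at least half of them satisfy $(\phi^j_u-\phi^j_v)^2\ge R_G(u,v)$. By Hoeffding's inequality, $J$ independent draws from Lemma~\ref{lem:potential} form w.h.p.\ a sketch of $H$, and hence of any $G$ with $L_H\preceq L_G$. A sketch defines a pseudometric
\begin{equation}\label{eq:rho}
\rho(u,v)=\frac1J\sum_j|\phi^j_u-\phi^j_v|,\qquad\text{with}\quad\sqrt{R_G(u,v)}\le2\rho(u,v).
\end{equation}
By convexity, $\sum_{e\in E(G)}w_e\rho(e)^2\le\frac1J\sum_j(\phi^j)^TL_G\phi^j$.

\subsection{Reading a Sketch}

Computing $\rho$ on all edges would take time $m\log n$. Instead we compare $J$-bit signatures, formed by rounding to randomly shifted grids as in locality sensitive hashing~\cite{DIIM04}. Draw $g_j\in[0,1]$ and $o_j\in[0,2]$ uniformly and independently. The \emph{signature} of a vertex $a$ at scale $t$ has the bits
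\[
\lfloor g_j\phi^j_a/t+o_j\rfloor\bmod2,\qquad j=1,\dots,J.
\]
Two signatures \emph{match} if they differ in at most $J/16$ bits. A signature takes $O(\log n)$ time to compute and fills $O(1)$ words. We can test a match in constant time with a table of size $O(n)$, built once.

\begin{lemma}\label{lem:signature}
Fix $a$, $b$ and $t$. W.h.p., the signatures match if $\rho(a,b)\le t/16$, and do not match if $R_G(a,b)\ge t^2$.
\end{lemma}

\begin{proof}
Let $y=|\phi^j_a-\phi^j_b|/t$. Given $g_j$, the $j$th bits differ with probability $\mathrm{dist}(g_jy,2\mathbb Z)$. The average over $g_j$ is at most $y/2$, and it is at least $\lfloor y\rfloor/(2y)\ge1/4$ when $y\ge1$. So the expected number of differing bits is at most $J/32$ in the first case and at least $J/8$ in the second. Apply Hoeffding's inequality.
\end{proof}

We can afford only $O(q)$ signatures over all scales. We therefore let nearby vertices share one, through a hierarchy of clusters like those used in metric compression~\cite{IW17}. The following lemma, proved in Appendix~\ref{sec:deferred}, supplies the scales.

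\begin{lemma}\label{lem:scales}
Let $G$ have at most $q$ vertices and $m\ge q$ edges. In time $O(m+q\log n)$ we can declare some edges \emph{negligible}, all with $\tau_e\le q/m$, and list $O(q\log n)$ scales, each at least $10$ times the previous one, with the following property. For every other edge $e$ we know the first scale $t$ with $w_et^2\ge q/m$. It satisfies $w_et^2\le100q/m$, and the list continues $10t,100t,\dots$ at least until it reaches a scale of at least $w_e^{-1/2}$.
\end{lemma}

\begin{algorithm}[ht]
\caption{$\mathrm{Bounds}(G,q,\phi,\kappa)$}\label{alg:bounds}
\textbf{Input:} A graph $G$ with at most $q$ vertices, a sketch $\phi$, and a cap $\kappa\in(0,1]$.

\textbf{Output:} Numbers $\theta_e\ge\min\{\kappa,\tau_e\}$.
\begin{enumerate}
\item If $q/m\ge\kappa$, return $\theta_e=\kappa$ for all $e$. Otherwise apply Lemma~\ref{lem:scales}. Set $\theta_e=q/m$ for negligible edges, and place every other edge at its first scale.
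\item Make each vertex a cluster, with itself as representative.
\item For each scale $t$ in increasing order, starting with no vertex marked:
\begin{enumerate}
\item Visit each edge $e=uv$ placed at $t$. Let $y=w_et^2$, and let $a,b$ be the representatives of $u,v$. Use the first rule that applies.
\begin{enumerate}
\item If $y\ge\kappa$ or $a=b$, accept $e$.
\item If $a$ and $b$ are both marked, accept $e$ when their signatures match.
\item With probability $y$, compute $\rho(u,v)$. If it is at most $t/32$, accept $e$, record a \emph{link} $ab$, mark $a$ and $b$, and compute their signatures at scale $t$.
\end{enumerate}
If $e$ is accepted, set $\theta_e=4y$. Otherwise move it to scale $10t$.
\item Take a maximal matching among the links of this scale, and attach each unmatched marked vertex to a matched neighbor. Merge the clusters in each resulting group, with an end of its matching link as the new representative.
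\end{enumerate}
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:bounds}
Let $Z=q+\sum_e\min\{\kappa,w_e\rho(e)^2\}$. W.h.p.\ Algorithm~\ref{alg:bounds} returns $\theta_e\ge\min\{\kappa,\tau_e\}$ for all $e$. It satisfies $\E\sum_e\theta_e=O(Z)$ and takes time $O((m/q+\log n)Z)$.
\end{lemma}

\begin{proof}
The case $q/m\ge\kappa$ is immediate. Otherwise, by a union bound, assume that Lemma~\ref{lem:signature} holds for all pairs and all listed scales.

\emph{Clusters.} We claim that at scale $t$ every vertex is within $\rho$-distance $t/64$ of its representative. If so, every link at this scale has length at most $t/32+2t/64=t/16$. A merge moves a representative along at most two links, and $t/64+2t/16\le10t/64$. This proves the claim by induction. Each group has at least two members, so the number of clusters falls by at least half the number of marked vertices. Hence there are at most $2q$ marks in the whole run. Each link creates a new mark, so there are at most $2q$ links.

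\emph{Correctness.} Suppose $e=uv$ is accepted with $y<\kappa$. Under rules (i) and (iii) we have $\rho(u,v)\le t/32$. Under rule (ii) we have $R_G(a,b)<t^2$. In each case \eqref{eq:rho} and the triangle inequality give $\sqrt{R_G(u,v)}\le2t$, so $\tau_e\le4y=\theta_e$.

\emph{The sum.} Negligible edges, and edges accepted at their first visit, contribute $O(q)$. Any other edge has $\theta_e=400y$, where $y<\kappa$ is the value at its last unsuccessful visit. If $\rho(e)>t/32$ at that visit, then $y\le\min\{\kappa,1024w_e\rho(e)^2\}$. Such edges contribute $O(Z)$.

If instead $\rho(e)\le t/32$, then $\rho(a,b)\le t/16$ and rule (ii) would have accepted $e$. So the visit used rule (iii). Given the past, a visit under rule (iii) with $\rho(e)\le t/32$ creates a link with probability exactly $y$. The expected sum of $y$ over all such visits is therefore the expected number of links, which is at most $2q$. (This is the counting argument of Karger, Klein and Tarjan~\cite{KKT95}.)

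\emph{Time.} The values $y$ for an edge grow geometrically from at least $q/m$. So the edge has $O(\theta_em/q)$ visits, and its values $y$ sum to $O(\theta_e)$. A visit takes expected time $O(1+y\log n)$, not counting signatures. The signatures take $O(q\log n)$ time in total. We store a cluster label at every vertex and relabel the smaller cluster in each merge, which also takes $O(q\log n)$ time in total.
\end{proof}

\subsection{Building the Chain}

It remains to build chains. Lemma~\ref{lem:detschur} lets us eliminate vertices without knowing any resistances, but each use multiplies the number of edges by some constant $\mu\ge1$. After $\nu$ rounds we sparsify again, using chains for smaller graphs. This needs only $O(\nu)$ recursive calls, while the number of vertices has fallen by the factor $\beta=(24/25)^\nu$. The constants $\nu$ and $K$ are fixed in the proof.

\begin{algorithm}[ht]
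\caption{$\mathrm{Reduce}(G,q)$ and $\mathrm{Chain}(H,q)$}\label{alg:chain}
$\mathrm{Reduce}(G,q)$. \textbf{Input:} A graph with at most $q$ vertices and $m$ edges.

\textbf{Output:} An $\eta/2$-sparsifier with at most $Kq\log n$ edges.
\begin{enumerate}
\item If $m\le Kq\log n$, return $G$.
\item Let $G'$ contain a spanning tree of $G$ and each other edge independently with probability $1/2$, at its original weight. Set $H=\mathrm{Reduce}(G',q)$ and run $\mathrm{Chain}(H,q)$.
\item Draw a sketch $\phi$ from this chain, and run $\mathrm{Bounds}(G,q,\phi,1/\log n)$. Sample $G$ by part 1 of Lemma~\ref{lem:sample}, with $p_e=\min\{1,4c_0\eta^{-2}\theta_e\log n\}$. Repeat this step until the sample has at most $Kq\log n$ edges, and return it.
\end{enumerate}
$\mathrm{Chain}(H,q)$. \textbf{Input:} A graph with at most $q$ vertices and at most $Kq\log n$ edges.

\textbf{Output:} A chain for $H$.
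\begin{enumerate}
\item Compute $H_1,\dots,H_\nu$ by Lemmas~\ref{lem:dominant} and~\ref{lem:detschur}, with error $\eta/2$. Return early if a single vertex remains.
\item Replace $H_\nu$ by $\mathrm{Reduce}(H_\nu,\beta q)$, and continue the sequence with $\mathrm{Chain}(H_\nu,\beta q)$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:chain}
For suitable constants $K$ and $\nu$, both routines are correct w.h.p. The routine $\mathrm{Chain}$ takes time $O(q\log n)$, and $\mathrm{Reduce}$ takes time $O(m+q\log n)$.
\end{lemma}

\begin{proof}
Assume inductively that the recursive calls are correct. Then $\mathrm{Chain}$ is correct by definition. In $\mathrm{Reduce}$ we have $L_H\preceq L_{G'}\preceq L_G$, so $\phi$ is a sketch of $G$. Each edge has either $\theta_e\ge\tau_e$ or $\theta_e\ge1/\log n$, and in the latter case $p_e=1$. So Lemma~\ref{lem:sample} applies to every sample drawn in Step 3.

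Next we bound the size of a sample. Apply Lemma~\ref{lem:reweight} to $G$ with $\alpha=1/(2c_0\log n)$. Let $\hat G$ be the resulting graph and $X$ the set of changed edges, so that $|X|=O(q\log n)$. By Lemma~\ref{lem:sample}, keeping each edge of $\hat G$ with probability $1/2$ and doubling its weight gives w.h.p.\ a Laplacian that is at least $\frac12L_{\hat G}$. We can couple this sample with $G'$ so that its Laplacian is at most $2L_{G'}$. Therefore
\[
L_{G-X}\preceq L_{\hat G}\preceq4L_{G'}\preceq5L_H.
\]
By Lemma~\ref{lem:potential}, the quantity $Z$ in Lemma~\ref{lem:bounds} has
\[
\E Z\le q+\frac{|X|}{\log n}+\frac5J\sum_j\E\,(\phi^j)^TL_H\phi^j=O(q).
\]
So a sample has $O(q\log n)$ edges in expectation, with a constant that depends on neither $K$ nor $\nu$. Take $K$ to be at least twice this constant. Then Step 3 runs at most twice in expectation and takes time $O(m+q\log n)$.

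For large $K$, the graph $G'$ has at most $2m/3$ edges w.h.p. Thus, if $m>Kq\log n$, a call to $\mathrm{Reduce}(G,q)$ takes time $O(m)$ plus at most
\begin{equation}\label{eq:calls}
1+\log_{3/2}\frac{m}{Kq\log n}
\end{equation}
calls to $\mathrm{Chain}(\cdot,q)$.

Let $T(q)$ be the worst expected time of $\mathrm{Chain}(\cdot,q)$. The graph $H_\nu$ has at most $\beta q$ vertices and at most $\mu^\nu Kq\log n$ edges. By~\eqref{eq:calls}, Step 2 makes at most $2+\log_{3/2}(\mu^\nu/\beta)\le c_1\nu$ calls to $\mathrm{Chain}(\cdot,\beta q)$, where $c_1$ is an absolute constant. Choose $\nu$ so that $c_1\nu\beta\le1/2$. Then
\[
T(q)\le c_1\nu\,T(\beta q)+O(q\log n),
\]
which gives $T(q)=O(q\log n)$. Finally, \eqref{eq:calls} is $O(m/(q\log n))$, which gives the bound for $\mathrm{Reduce}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:er}]
Compute $H=\mathrm{Reduce}(G,q)$ and a chain for $H$. Draw a sketch from the chain, and run $\mathrm{Bounds}$ on $G$ with $\kappa=1$. Since $L_H\preceq L_G\preceq e^{\eta/2}L_H$, this is a sketch of $G$, and $\E Z=O(q)$. By Lemma~\ref{lem:bounds}, the time is $O(m+q\log n)$ and $\E\sum_e\theta_e=O(q)$. Repeat with fresh sketches until the sum is at most twice this bound. As $\tau_e\le1$, the numbers $r_e=\theta_e/w_e$ are upper bounds on the resistances.
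\end{proof}

This also completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:schur}.

\appendix
\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:dominant}]
Scan $U$ in any order. Give each vertex the color, out of five, to which it has the least weight among earlier vertices. Do the same in reverse order with five new colors. Within each of the $25$ classes defined by a pair of colors, a vertex keeps at most a fifth of its weight to earlier vertices and a fifth of its weight to later ones. Take the largest class.
\end{proof}

For Lemma~\ref{lem:detschur} we follow the approach of~\cite{KLPSS16}. A \emph{product biclique} has two sides with positive numbers $x_i$ and $y_j$, and an edge $ij$ of weight $x_iy_j$. A \emph{product clique} has an edge of weight $x_ix_j$ between every two vertices.

\begin{lemma}\label{lem:clique}
Fix $\delta>0$. A product clique or biclique on $s$ vertices has a $\delta$-sparsifier with $O(s)$ edges that can be computed deterministically in time $O(s)$. For a biclique, the sparsifier is bipartite with the same sides.
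\end{lemma}

\begin{proof}
A clique is obtained from a biclique with equal sides by identifying the sides and halving the weights. So consider a biclique, and normalize $x$ and $y$ to probability distributions. The energy of values $f,g$ on the two sides is $\E(f_i-g_j)^2\ge\Var f+\Var g$, where $i$ and $j$ are independent. Another coupling of $x$ and $y$ changes this energy by twice the covariance. It thus suffices to find a sparse coupling under which all $f$ and $g$ have correlation at most $2\zeta$ in absolute value, where $\zeta$ is a small constant multiple of $\delta$.

Take a perfect square $N=O(s)$ with $N\ge s/\zeta$. A constant power of the Margulis--Gabber--Galil graph~\cite[Section 8]{HLW06} is a regular graph on $\{0,\dots,N-1\}$ of constant degree, constructible in $O(N)$ time, whose nontrivial normalized eigenvalues are at most $\zeta$ in absolute value. Lay out each distribution as consecutive subintervals of $[0,1]$, and cut $[0,1]$ into $N$ equal cells. Choose a uniform directed edge $(c,c')$ of the expander and a uniform $\omega\in[0,1]$. Couple the vertex at position $(c+\omega)/N$ on one side with the vertex at position $(c'+\omega)/N$ on the other. The marginals are correct. The support has size $O(N+s)$ and is found by merging the breakpoints of adjacent cells.

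Let $f$ and $g$ have mean zero. Put $f^\omega(c)=f((c+\omega)/N)$, and let $\bar f^\omega$ be its average over $c$. Define $g^\omega$ and $\bar g^\omega$ likewise. The eigenvalue bound, followed by Cauchy--Schwarz over $\omega$, gives
\[
|\E f_ig_j|\le\E|\bar f^\omega\bar g^\omega|+\zeta\sqrt{\Var f\,\Var g}.
\]
Now $\bar f^\omega$ is also the average deviation of $f^\omega(c)$ from the mean of $f$ on cell $c$. This deviation vanishes on all but $s$ cells, so $\E(\bar f^\omega)^2\le(s/N)\Var f$. The same holds for $g$, and the correlation is at most $2\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:detschur}]
Let $C=V\setminus F$. For $u\in F$, let $a_u$ and $b_u$ be its weights to $F$ and to $C$. Put $\varrho=\max_ua_u/b_u\le1/4$. We describe a step that replaces $\varrho$ by at most $\varrho^2$.

Replace $F$ by two copies $F'$ and $F''$. Replace an edge $uc$ with $u\in F$ and $c\in C$ by $u'c$ and $u''c$, and an edge $uv$ inside $F$ by $u'v''$ and $u''v'$, all of half the weight. The energy is convex and symmetric in the two copies, so the Schur complement onto $C$ is unchanged. The set $F''$ is independent. Eliminating $u''$ creates a product clique on its neighbors, which we split into a clique inside $F'$, a clique inside $C$, and a biclique between them. Sparsify each piece by Lemma~\ref{lem:clique}. This multiplies the number of edges by a constant and adds $\delta$ to the error.

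Sparsifiers do not increase degrees. So the new weight from $v'$ to $F'$ is at most $\sum_{u\in F}(w_{uv}/2)(a_u/d_u)\le\varrho a_v/2$, while its weight to $C$ is at least $b_v/2$. The new ratio is therefore at most $\varrho^2$.

After $j=O(1)$ steps we have $\varrho\le\gamma/4$. Perform one more step, but omit the cliques inside $F'$. Averaging $(f_a-f_b)^2\le2(f_a-f_c)^2+2(f_b-f_c)^2$ over the neighbors $c\in C$, in proportion to their weights, shows that each omitted clique is at most $2\varrho$ times its biclique in the Loewner order. Now $F'$ is independent, and we eliminate it using Lemma~\ref{lem:clique}. The total error is at most $(j+2)\delta+2\varrho$, which is at most $\gamma$ for $\delta=\gamma/(2j+4)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Put $y=\ell x$, $f=(1+y/h)^{-h}$ and $g=(1-y/\ell)^\ell$. Then $g\le e^{-y}\le f\le(1+y/2)^{-2}$. From $\ln(1+z)\ge z-z^2/2$ we get $f-e^{-y}\le fy^2/(2h)$. From $e^yg\ge(1-y^2/\ell^2)^\ell\ge1-y^2/\ell$ we get $e^{-y}-g\le e^{-y}y^2/\ell$. Hence
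\[
f-g\le\frac3{2h}\cdot\frac{y^2}{(1+y/2)^2}\le\frac6h\cdot\frac y{1+y}\le\frac6h(1-e^{-y})\le\frac6h(1-g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
Compute a maximum spanning tree in time $O(m+q\log q)$~\cite{FT87}, and sort its edges. For each edge $e$, find a lightest tree edge $f$ on the tree path between its ends. This is a lowest common ancestor query in the merge tree of Kruskal's algorithm, and takes constant time~\cite{HT84}. We have $w_e\le w_f$ and $\tau_e\le qw_e/w_f$. Declare $e$ negligible if $w_e\le w_f/m$. Otherwise
\[
\left[\sqrt{q/(mw_e)},\ 10/\sqrt{w_e}\right]\subseteq I_f:=\left[1/\sqrt{mw_f},\ 10\sqrt{m/w_f}\right].
\]
Merge the intervals $I_f$ that overlap or come within a factor $10$ of each other. In each merged interval, list the geometric progression of ratio $10$ that starts at its left end. Each $I_f$ accounts for $O(\log n)$ scales. Record where each $I_f$ begins in the list. An edge then finds its first scale in constant time, from the logarithm of a ratio of size $m^{O(1)}$.
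\end{proof}

\end{document}
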